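\documentclass[12pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\let\eps\varepsilon
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{A Kakeya maximal function estimate in $\RR^4$\\ at dimension $13/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2018, Zahl used a discretized version of Severi's theorem to obtain a Kakeya maximal function estimate in $\RR^4$ beyond Wolff's exponent $3$. Later work raised the exponent to about $3.06$. We prove the estimate at dimension $13/4$. This is the exponent in the trilinear estimate of Guth and Zahl, now with no transversality hypothesis. The proof combines a multiscale planebrush argument with a trilinear estimate for tubes whose directions lie in a thin plank.
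\end{abstract}

\section{Introduction}
In \cite{Z}, Zahl established a discretized form of Severi's classification of the hypersurfaces in four-space that contain many lines. It implies that the lines lying close to a hypersurface of bounded degree have an essentially two-dimensional set of directions. The principal application was to the Kakeya maximal function conjecture. As usual, a $\delta$-tube is the $\delta$-neighborhood of a unit segment.

\begin{conj}\label{conj}
Let $1<p\le 4$ and $\eps>0$. Every set $\tubes$ of $\delta$-tubes in $\RR^4$ with $\delta$-separated directions satisfies
\begin{equation}\label{maximal}
\Big\Vert\sum_{T\in\tubes}\chi_T\Big\Vert_{p'}\le C_\eps\,\delta^{1-4/p-\eps}.
\end{equation}
\end{conj}

Inequality \eqref{maximal} is known as the maximal function estimate at dimension $p$. It becomes stronger as $p$ grows. We prove it for $p=13/4$.

\begin{thm}\label{main}
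Let $\eps>0$. Every set $\tubes$ of $\delta$-tubes in $\RR^4$ with $\delta$-separated directions satisfies
\[
\Big\Vert\sum_{T\in\tubes}\chi_T\Big\Vert_{13/9}\le C_\eps\,\delta^{-3/13-\eps}\,(\delta^3\#\tubes)^{9/13}.
\]
In particular, Conjecture \ref{conj} holds for $1<p\le 13/4$.
\end{thm}

Tubes through a common point show that the power of $\delta$ is optimal, apart from the $\eps$. We do not prove Conjecture \ref{conj} for any $p>13/4$; Remark \ref{limit} identifies the case that prevents this.

\subsection{Earlier progress}
Wolff \cite{W} proved \eqref{maximal} for $p=3$. Zahl \cite{Z} passed this exponent by combining his direction bound with the work of Guth and Zahl \cite{GZ}. His result was first stated with $p=3+1/28$, which was later corrected to $3+1/40$. The direction bound was extended to all dimensions by Katz and Rogers \cite{KR}, and its $\eps$ loss was removed by Binyamini and Salant \cite{BS}.

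Katz and Zahl \cite{KZ} introduced the planebrush and reached $p=3.049$. Borges, Chan, Chen, Liu, Xi and Zhan \cite{BCCLXZ} obtained $p=3.0543$. The best previous exponent known to us is $p=3.06056$, due to Moreira \cite{M}.

The number $13/4$ has appeared before under additional hypotheses. Guth and Zahl \cite{GZ} obtained it when typical triples of tubes through a point are quantitatively linearly independent. Rai Choudhuri \cite{R1} obtained it as a bound for the Hausdorff dimension of sticky Kakeya sets.

For the Hausdorff dimension of general Kakeya sets in $\RR^4$, Rai Choudhuri \cite{R2} proved the bound $3.073$, and a preprint of OpenAI \cite{O2} announces the full value $4$. The latter would supersede the bound $13/4$ that follows from Theorem \ref{main}. A dimension bound, however, does not provide the dependence on the density of the shadings that \eqref{maximal} requires. We use neither \cite{O2} nor the recent three-dimensional results \cite{WZ,O1}.

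\subsection{Proof sketch}
The difficult case is the one in which the tubes through a point lie close to a plane, but not within $\delta$ of it. The trilinear estimate then loses a power of the angle, and the planebrush sees only the coarse scales. We deal with this case in four steps.

First, if the tubes fall into groups that do not interact and whose directions lie in thin slabs, we rescale one group. Repeating this gives a \emph{non-degenerate} arrangement (Section \ref{slabs}). Rescaling the convex sets in which tubes cluster is an idea familiar from \cite{WZ}.

Second, we examine the directions through a point at smaller and smaller angular scales, as in the broad--narrow method of \cite{BG}. We stop when the tubes have been sorted into classes with directions in $\phi\times r\times r$ boxes, or \emph{planks}, and each class is trilinear after its plank is rescaled. At every earlier scale, either the directions through a point do not branch, or they follow a line that turns as the point moves along a tube (Section \ref{stopping}).

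Third, suppose that $\nu$ classes pass through a typical point. The turning just described implies that, for two given points, only boundedly many pairs of their classes meet in a typical way. Hence a class meets only a fraction $\nu^{-2}$ of all the tubes (Section \ref{brush}). This is a version of the planebrush of \cite{KZ} that handles all scales at once. It loses no power of the shading density at the individual scales.

Fourth, since few tubes meet a given class, those that do must meet it in many points. They cross the class at a large angle, and we use them as the third family in the trilinear argument of \cite{GZ} (Section \ref{trilinear}). This gains exactly the factor $\nu$ that was lost by passing to one class (Section \ref{endgame}).

\section{A primer on lines and incidences}
We give a point of $\RR^4$ coordinates $(t,\xi)\in\RR\times\RR^3$ and call $t$ its time. A \emph{line} $\ell=(a,v)$ is the graph of $\ell(t)=a+tv$, and $v\in\RR^3$ is its \emph{direction}. Directions are always $O(1)$. Families of lines are indexed families, so repetitions are allowed.

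The number $\delta$ is a power of $2$, and a \emph{point} is an element $x=(t,\xi)$ of $\delta\ZZ^4$ with $0\le t<1$. A line \emph{passes near} $x$ if $|\xi-\ell(t)|\le C_0\delta$, where $C_0\ge1$ is a fixed constant. Theorem \ref{main} will be deduced from the following statement.

\begin{thm}\label{discrete}
Let $\eps>0$, and let $\cL$ be a set of lines with $\delta$-separated directions of size at most $C_0$. For each $\ell\in\cL$, let $Y(\ell)$ be a set of $k$ points with distinct times such that $\ell$ passes near each of them. Then
\[
\#\bigcup_{\ell\in\cL}Y(\ell)\gtrsim_{\eps,C_0}\delta^{\eps}\,k^{13/4}\,\delta^3\#\cL .
\]
\end{thm}

\subsection{Results that we will use}
\begin{thm}[{\cite[Corollary 1.2 and Remark 1.1]{Z}; see also \cite{KR}}]\label{directions}
Let $P$ be a nonzero polynomial on $\RR^4$ of degree at most $d$, let $c,\eps>0$, and let $0<\beta\le1$. The directions of the lines that meet $N_\beta(Z(P)\cap B(0,1))$ in length at least $c$ can be covered by $O_{d,c,\eps}(\beta^{-2-\eps})$ balls of radius $\beta$.
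\end{thm}

\begin{thm}[\cite{BG,CV}]
Let $\tubes_1,\tubes_2,\tubes_3$ be finite families of $\delta$-neighborhoods of lines in $\RR^4$, and let $e(T)$ be a unit vector parallel to $T$. Then
\[
\int\Big(\sum_{T_i\in\tubes_i}\chi_{T_1}\chi_{T_2}\chi_{T_3}\,|e(T_1)\wedge e(T_2)\wedge e(T_3)|\Big)^{1/2}\lesssim\delta^4(\#\tubes_1\,\#\tubes_2\,\#\tubes_3)^{1/2}.
\]
\end{thm}

Write $\Delta(\ell_1,\ell_2,\ell_3)=|(v_2-v_1)\wedge(v_3-v_1)|$. Up to a constant, this is at most the wedge product of the three unit tangent vectors. Thus for any families of lines $\cL_1,\cL_2,\cL_3$,
\begin{equation}\label{multilinear}
\sum_x\Big(\sum_{\ell_i\in\cL_i\text{ passing near }x}\Delta(\ell_1,\ell_2,\ell_3)\Big)^{1/2}\lesssim(\#\cL_1\,\#\cL_2\,\#\cL_3)^{1/2}.
\end{equation}

The next lemma is a form of the grains decomposition of \cite{GZ}.

\begin{lem}\label{grains}
Let $\eps>0$, and let $F$ be a set of at most $\delta^{-O(1)}$ points. There are a number $D\ge1$ and disjoint sets $G\subset F$, called grains, with the following properties.
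\begin{itemize}
\item $\sum_G\#G\gtrsim\#F/\log(1/\delta)$, and each grain has $\#G\lesssim_\eps\delta^{-\eps}D^{-4}\#F$.
\item Each grain lies within $C_0\delta$ of the zero set $Z_G$ of a nonzero polynomial of degree $O_\eps(1)$.
\item Each line passes near points of at most $D$ grains.
\end{itemize}
\end{lem}
\begin{proof}
By the polynomial partitioning theorem \cite{GK}, for every finite $X\subset\RR^4$ and $d\ge1$ there is a nonzero polynomial of degree at most $d$, with zero set $Z$, such that each component of $\RR^4\setminus Z$ contains at most $Cd^{-4}\#X$ points of $X$. Let $G(X)$ consist of the points of $X$ within $C_0\delta$ of $Z$. Group the other points of $X$ by components, and call the groups the children of $X$. A line that passes near a point of a child enters the corresponding component. It therefore does so for at most $d+1$ children.

Iterate, starting from $F$. A set of generation $s$ has at most $(Cd^{-4})^s\#F$ points, so for large $d$ there are $O(1+\log(1/\delta)/\log d)$ generations. Take as grains the sets $G(X)$ from the generation $s$ in which they contain the most points, and let $D=(d+1)^s$. Then $\#G\le(16C)^sD^{-4}\#F$. If $d$ is large in terms of $\eps$, then $(16C)^s\lesssim\delta^{-\eps}$.
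\end{proof}

\subsection{Refinements and labels}
From now on $\delta$ runs through a sequence tending to $0$, and all objects depend on $\delta$. We pass to subsequences finitely many times, usually without comment, and we assume that $\delta$ is small. Implicit constants may depend on fixed parameters such as $\eps$, $C_0$ and the number $\gamma$ below. We write $X\lessapprox Y$ if $X\lesssim_\alpha\delta^{-\alpha}Y$ for every $\alpha>0$, and $X\approx Y$ if $X\lessapprox Y\lessapprox X$.

An \emph{incidence structure} is a nonempty set $\cI$ of at most $\delta^{-O(1)}$ pairs $(\ell,x)$, with the uniform probability measure. If $(\ell,x)\in\cI$, we call $\ell$ a line through $x$ and $x$ a point on $\ell$. A \emph{refinement} is a subset $\cI'$ with $\#\cI'\gtrapprox\#\cI$.

An event is \emph{negligible} if its probability is $O(\delta^c)$ for some $c>0$. Negligible subsets of $\cI$ remain negligible in every refinement. A subset that is not negligible is a refinement along a subsequence.

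A \emph{label} of $\ell$ is a function of $\ell$, and similarly for $x$ or any other variable. A \emph{random label} may also depend on auxiliary randomness that is independent of the incidence. For example, a random line through $x$ is a random label of $x$. We will use two observations repeatedly.
\begin{itemize}
\item If an event is negligible for every choice of labels, then it is negligible for random labels. Indeed, we can fix the auxiliary randomness without decreasing the probability.
\item If a variable $X$ takes $O(1)$ values for each value of $X'$, then $X$ is a function of $X'$ on a refinement.
\end{itemize}

For a function $X$ on $\cI$, let $[X]$ be the number of its values. We say that $X$ is \emph{uniform} if each value is taken $\approx\#\cI/[X]$ times. The following standard lemma uses the pruning argument of \cite{DG}.

\begin{lem}\label{uniform}
Given functions $X_1,\dots,X_q$ on $\cI$, with $q=O(1)$, there is a refinement on which all of them are uniform.
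\end{lem}
\begin{proof}
By pigeonholing, there are numbers $m_i$ and a refinement $\cI_1$ such that every fiber of $X_i$ in $\cI$ that meets $\cI_1$ has between $m_i$ and $2m_i$ elements. There are at most $\#\cI/m_i$ such fibers. Repeatedly delete from $\cI_1$ any fiber of any $X_i$ that has fewer than $m_i\#\cI_1/(2q\#\cI)$ elements left. At most half of the original set $\cI_1$ is deleted, and each remaining fiber of $X_i$ has $\approx m_i$ elements.
\end{proof}

\section{Replacing the lines by a non-degenerate family}\label{slabs}
In this section we remove clustering in slabs and record the transversality that results.

\subsection{Non-degenerate structures}
\begin{defn}
Let $\tau\sim\delta^c$ with $c>0$. An incidence structure is \emph{$\tau$-non-degenerate} if, for all labels $n(\ell),n'(x)\in S^2$ and $b(x)\in\RR$, the event
\[
|n(\ell)-n'(x)|\le\tau,\qquad |n'(x)\cdot v-b(x)|\le\tau
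\]
is negligible.
\end{defn}

In the next two lemmas, $\cI$ is $\tau$-non-degenerate, $(\ell_1,x)$ is a random incidence, and $\ell_2$ is an independently chosen random line through $x$. The roles of $\ell_1$ and $\ell_2$ are symmetric. Both lemmas use only the directions of the lines, and not their positions.

\begin{lem}\label{twoLines}
Let $g\in S^2$ be a random label of $\ell_1$. Outside a negligible event,
\[
|v_2-v_1|\ge\tau\qquad\text{and}\qquad|(v_2-v_1)\wedge g|\ge\tau^3 .
\]
\end{lem}
\begin{proof}
For the first inequality, take $n=n'=e_1$ and $b=e_1\cdot v_2$.

Suppose the second fails on a non-negligible event, and let $\ell_3$ be another independent line through $x$. By Cauchy--Schwarz and the first inequality, there is a non-negligible event on which
\[
|(v_2-v_1)\wedge g|<\tau^3,\qquad|(v_3-v_1)\wedge g|<\tau^3,\qquad|v_3-v_2|\ge\tau .
\]
After fixing a sign, $g'=\pm(v_3-v_2)/|v_3-v_2|$ satisfies $|g-g'|\lesssim\tau^2$ on a non-negligible part of this event. We may also fix $i$ with $|g\times e_i|\ge1/2$. Let $n$ and $n'$ be the normalizations of $g\times e_i$ and $g'\times e_i$, and let $b=n'\cdot v_2$. Then $n$ is a random label of $\ell_1$, while $n'$ and $b$ are random labels of $x$. Both $|n-n'|$ and $|n'\cdot v_1-b|$ are $O(\tau^2)$, a contradiction.
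\end{proof}

A random label $f\in S^2$ of $\ell$ is \emph{$\psi$-spread} if the event $|f\wedge g|\le\psi$ is negligible for every label $g(\ell)\in S^2$. Here $0<\psi\le1$.

\begin{lem}\label{determinant}
Let $f_1,f_2$ be $\psi$-spread random labels of $\ell_1,\ell_2$, defined with independent auxiliary randomness. Outside a negligible event,
\[
|\det(v_2-v_1,f_1,f_2)|\ge\tau^8\psi .
\]
\end{lem}
\begin{proof}
Suppose not. Put $e=v_2-v_1$, and let $f_i'$ be an independent copy of $f_i$ given $\ell_i$. By two applications of Cauchy--Schwarz, there is a non-negligible event on which the determinant is smaller than $\tau^8\psi$ for all four choices of primes. After removing negligible events, we also have $|f_i\wedge f_i'|\ge\psi$ and $|e\wedge f_i|\ge\tau^3$ for $i=1,2$.

Let $n_i$ be a unit normal to $f_i$ and $f_i'$, and let $m_i$ be a unit normal to $e$ and $f_i$. Then $|m_2\cdot f_1|$ and $|m_2\cdot f_1'|$ are at most $\tau^5\psi$, so $m_2=\pm n_1+O(\tau^5)$. Likewise $m_1=\pm n_2+O(\tau^5)$. Since $m_2\cdot e=0$ and $|m_2\cdot f_1|\le\tau^5$, we also have $m_2=\pm m_1+O(\tau^2)$. Consequently
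\[
n_1=\pm n_2+O(\tau^2),\qquad n_2\cdot v_1=n_2\cdot v_2+O(\tau^5).
\]
Now $n_1$ is a random label of $\ell_1$, and $(n_2,n_2\cdot v_2)$ is a random label of $x$. After fixing the sign, this contradicts non-degeneracy.
\end{proof}

\subsection{The reduction}
\begin{defn}
A \emph{$(k,\eta)$-configuration} is an incidence structure in which $\ell$ passes near $x$ for every incidence $(\ell,x)$, and the following hold.
\begin{enumerate}
\item[(C1)] $\#\cI\gtrapprox k\,[\ell]$.
\item[(C2)] The probability that $v$ lies in any given $\delta$-ball is $\lessapprox\delta^3/\eta$.
\item[(C3)] For every $c>0$ and every label $t_0(\ell)$, the event $|t-t_0(\ell)|\le\delta^c$ is negligible.
\end{enumerate}
\end{defn}
These conditions and non-degeneracy all pass to refinements. Fix a small $\gamma>0$, and set
\[
K\sim\delta^{-\gamma}\ \text{ a power of }2,\qquad\tau=K^{-1/9}.
\]
Sections \ref{trilinear}--\ref{endgame} prove the following estimate.

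\begin{prop}\label{core}
There is an absolute constant $C$ such that every $\tau$-non-degenerate $(k,\eta)$-configuration satisfies, along a subsequence,
\[
[x]\gtrapprox K^{-C}k^{13/4}\eta^{2/3}.
\]
\end{prop}

The next proposition supplies such configurations.

\begin{prop}\label{reduction}
Let $\cL$ and $Y$ be as in Theorem \ref{discrete}. Put $E=\bigcup Y(\ell)$ and $\eta_0=\delta^3\#\cL$. Assume the two-ends condition
\begin{equation}\label{twoEnds}
\#\{(t,\xi)\in Y(\ell):t\in I\}\le8|I|^\eps k\quad\text{for all $\ell$ and all intervals $I$ with $|I|\ge\delta$.}
\end{equation}
Then, along a subsequence, either $\#E/\eta_0\gtrapprox\delta^{-4}$, or there is a $\tau$-non-degenerate $(k,\eta)$-configuration with $\eta\lesssim1$ and $[x]/\eta\lessapprox\#E/\eta_0$.
\end{prop}
\begin{proof}
\emph{Step 1: rescaling slabs.}
Replace each line $(a,v)$ by all the lines $(a,v')$ with $v'\in\delta^6\ZZ^3$ and $|v'-v|\le\delta/3$. Give each of them the set of points of the original line. This defines an incidence structure $\cI_0$ whose lines have distinct directions, with $\delta^{18}[\ell]\sim\eta_0$.

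Let $\sigma=\tau^{1/14}$. We will modify a triple consisting of a set $\cI\subset\cI_0$, a vector $v_0$, and a linear map $A$ of $\RR^3$ whose singular values are at least $1$. The following properties will be maintained.
\begin{enumerate}
\item[(i)] The vectors $w=A(v-v_0)$ are $O(1)$.
\item[(ii)] Every line of $\cI$ has $\gtrapprox k$ incidences in $\cI$.
\item[(iii)] $[x]/(\delta^{18}[\ell])\lessapprox\#E/\eta_0$.
\end{enumerate}
We start with $\cI_0$, $v_0=0$ and the identity map.

Suppose that $\cI$, with the vectors $w$ as its directions, is not $\sigma$-non-degenerate, and take labels that witness this. Round $n(\ell)$ to an element $\hat n$ of a $\sigma$-net of $S^2$, and round $\hat n\cdot w$ to a multiple of $\sigma$. Call the resulting pair $h(\ell)$. On a refinement, $h$ takes $O(1)$ values for each $x$. On a further refinement it is therefore a function of $x$ as well as of $\ell$.

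Discard the lines that have less than half the average number of incidences. No line has more than $k$ incidences, so (ii) and (iii) still hold. The values of $h$ partition both the lines and the points, so (iii) holds for the incidences with some one value of $h$. Keep only these. Their vectors $w$ lie within $O(\sigma)$ of a plane. Move one of them to the origin, and dilate by $\sigma^{-1}$ in the direction normal to the plane. This preserves (i) and multiplies $|\det A|$ by $\sigma^{-1}$.

We stop when $\cI$ is $\sigma$-non-degenerate or $|\det A|>\delta^{-4}$. This takes $O(1)$ steps, and at the end $\Vert A\Vert\le|\det A|\le\delta^{-5}$. Put $\eta=\delta^{18}|\det A|\,[\ell]$. The vectors $w$ belong to a translated lattice whose cells have volume $\delta^{18}|\det A|$ and diameter $O(\delta)$. Hence any $\delta$-ball contains $O(\delta^3[\ell]/\eta)$ of them, and $\eta\lesssim1$. If $|\det A|>\delta^{-4}$, then (iii) gives
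\[
\#E/\eta_0\gtrapprox|\det A|/\eta\gtrsim\delta^{-4}.
\]
We may therefore assume that $\cI$ is $\sigma$-non-degenerate.

\emph{Step 2: returning to the lattice $\delta\ZZ^4$.}
Let $B=\delta\ZZ^3\cap A(B(0,10\delta))$, so that $\#B\sim|\det A|$. Given $(\ell,x)\in\cI$ with $x=(t,\xi)$, and given $b\in B$, let $\tilde\ell$ be the line $(Aa+b,w)$, indexed by $(\ell,b)$. Let $\tilde x$ be a lattice point nearest to $(t,\tilde\ell(t))$. The pairs $(\tilde\ell,\tilde x)$ form an incidence structure $\tilde\cI$ with $\#B\,\#\cI$ elements. We call $(\tilde\ell,\tilde x)$ a \emph{lift} of $(\ell,x)$.

Conditions (C1) and (C2) follow from Step 1, and (C3) follows from (ii) and \eqref{twoEnds}. Since
\[
\tilde\ell(t)\in A(\xi-tv_0)+A\big(B(0,O(\delta))\big),
\]
each $x$ gives rise to $O(|\det A|)$ points $\tilde x$. Thus $[\tilde x]/\eta\lessapprox\#E/\eta_0$ by (iii).

\emph{Step 3: $\tilde\cI$ is $\tau$-non-degenerate.}
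Suppose not. As in Step 1, there are a refinement $\cJ\subset\tilde\cI$ and a label $h$ of $\tilde\ell$ that is also a label of $\tilde x$ on $\cJ$. The directions with a given value of $h$ lie within $O(\tau)$ of a plane.

Let $\theta=c\,\#\cJ/\#\tilde\cI\gtrapprox1$, with $c$ a small constant, and let $\deg$ denote the number of incidences in $\cI$. Repeatedly delete from $\cJ$ any line $\tilde\ell$ with fewer than $\theta\deg\ell$ incidences left, and any pair $(x,\tilde x)$ with fewer than $\theta\deg x$ incidences left. We have
\[
\sum_{\tilde\ell}\deg\ell+\sum_{(x,\tilde x)}\deg x\lesssim\#B\,\#\cI ,
\]
so at least half of $\cJ$ survives.

Choose a random incidence $(\ell_1,x)$ of $\cI$, and extend it in both directions to a random walk $\ell_0,x_0,\ell_1,x,\ell_2,x_2,\ell_3$. With probability $\gtrsim\theta$, the initial incidence has a surviving lift. Each further step can be lifted to a surviving incidence with conditional probability $\gtrsim\theta$; here we use that $\ell$ and $\tilde x$ determine $b$ up to $O(1)$ choices. So the whole walk lifts with probability $\gtrsim\theta^6$. The label $h$ is constant along a lifted walk, and therefore
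\[
|\det(w_2-w_1,\,w_0-w_1,\,w_3-w_2)|\lesssim\tau=\sigma^{14}
\]
on a non-negligible event.

On the other hand, apply Lemma \ref{twoLines} to $\cI$. The vectors $w_0-w_1$ and $w_3-w_2$ have length at least $\sigma$ outside a negligible event. Their normalizations are $c'\sigma^3$-spread random labels of $\ell_1$ and $\ell_2$, for some constant $c'>0$. By Lemma \ref{determinant}, the determinant is $\gtrsim\sigma^{8+3+2}=\sigma^{13}$ outside a negligible event. This is a contradiction.
\end{proof}

\section{A trilinear estimate in a plank}\label{trilinear}
In this section we adapt the trilinear argument of Guth and Zahl \cite{GZ}. There are two changes. The directions are confined to a plank, and there is a second family $\cL'$ whose directions need not be separated.

\begin{prop}\label{plank}
Let $\delta\le r\le\phi\le1$. Let $F$ be a set of at most $\delta^{-O(1)}$ points, and let $\cL,\cL'$ be families of lines. Suppose that the directions of $\cL$ lie in an $O(\phi)\times O(r)\times O(r)$ box, and that at most $M$ lines of $\cL$ have their direction in any one $\delta$-ball. For each $x\in F$, let $\cL(x)\subset\cL$ and $\cL'(x)\subset\cL'$ consist of lines passing near $x$. Assume that $\#\cL(x)\lessapprox\mu$ and that
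\begin{enumerate}
\item[(a)] $\Delta\ge\omega$ for $\gtrapprox\mu^3$ triples in $\cL(x)^3$;
\item[(b)] $\Delta\ge\omega'$ for $\gtrapprox\mu^2\mu'$ triples in $\cL(x)^2\times\cL'(x)$.
\end{enumerate}
Put $k=\mu\,\#F/\#\cL$ and $k'=\mu'\#F/\#\cL'$. Then
\begin{equation}\label{plankBound}
\#F\gtrapprox\Big(\frac{\omega k^4\delta^3\#\cL}{\phi rM}\Big)^{1/4}\big(\omega k^3\big)^{5/12}\big(\omega'k^2k'\big)^{1/3}.
\end{equation}
\end{prop}
\begin{proof}
Apply Lemma \ref{grains} with an arbitrary $\eps>0$. In this proof we also allow $\lessapprox$ to hide a factor $\delta^{-O(\eps)}$, which is harmless because $\eps$ does not appear in \eqref{plankBound}. We will show that
\begin{equation}\label{three}
\#F\gtrapprox D^{-3}\,\frac{\omega k^4\delta^3\#\cL}{\phi rM},\qquad\#F\gtrapprox D\omega k^3,\qquad\#F\gtrapprox D\omega'k^2k'.
\end{equation}
The geometric mean of these bounds with weights $\frac14,\frac5{12},\frac13$ is \eqref{plankBound}.

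\emph{The second and third bounds.}
Let $N_G$ and $N_G'$ be the numbers of lines of $\cL$ and $\cL'$ that pass near a point of the grain $G$. By (b) and \eqref{multilinear},
\[
\#G\,(\omega'\mu^2\mu')^{1/2}\lessapprox(N_G^2N_G')^{1/2}.
\]
Raise this to the power $2/3$ and sum over $G$. By Lemma \ref{grains},
\[
\sum_G N_G\le D\#\cL,\qquad\sum_G N'_G\le D\#\cL',\qquad\sum_G(\#G)^{2/3}\gtrapprox D^{4/3}(\#F)^{2/3}.
\]
H\"older's inequality now gives $D\omega'\mu^2\mu'(\#F)^2\lessapprox(\#\cL)^2\#\cL'$, which is the third bound. The second follows in the same way from (a).

\emph{The first bound.}
Let $C_1$ be a large constant. For a line $\ell$ and a grain $G$, the set
\[
\{t\in(-1,2):\dist((t,\ell(t)),Z_G)<C_1\delta\}
\]
is semi-algebraic of bounded complexity, so it is a union of $O(1)$ intervals. If $x\in G$ and $\ell\in\cL(x)$, let $I(\ell,x)$ be the interval that contains the time of $x$. Its length is between $\delta$ and $3$. Each line has $O(D)$ intervals $I(\ell,x)$ in total.

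By pigeonholing, there are dyadic numbers $s=s_1\ge s_2,s_3$ and a set $F_1\subset\bigcup G$, with $\#F_1\gtrapprox\#F$, that have the following property. Put
\[
\cL_i(x)=\{\ell\in\cL(x):s_i\le|I(\ell,x)|<2s_i\}.
\]
Then for each $x\in F_1$, we have $\Delta\ge\omega$ for $\gtrapprox\mu^3$ triples in $\cL_1(x)\times\cL_2(x)\times\cL_3(x)$. In particular $\#\cL_1(x)\gtrapprox\mu$. A line belongs to $\cL_1(x)$ for $O(Ds/\delta)$ points $x$. Hence $\mu\#F\lessapprox(Ds/\delta)\#\cL$, that is,
\begin{equation}\label{sLarge}
s\gtrapprox k\delta/D.
\end{equation}

Let $v_*$ be the center of the box of directions. Let $S$ be the linear map that scales the axes of the box by $\phi,r,r$, and put $\Phi(t,\xi)=(t,S^{-1}(\xi-tv_*))$. The map $\Phi$ is $O(1/r)$-Lipschitz, and it sends the lines of $\cL$ to lines with directions $O(1)$.

Cut each set $G\cap F_1$ into pieces $H$, using the preimages under $\Phi$ of a grid of cubes of side $\max(s,\delta/r)$. Let $\cL_i(H)=\bigcup_{x\in H}\cL_i(x)$. The points near $\ell$ whose times lie in an interval of length $O(s)$ meet $O(1)$ of these preimages. Thus
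\begin{equation}\label{pieces}
\sum_H\#\cL_i(H)\lesssim D\#\cL,\qquad i=1,2,3.
\end{equation}

We claim that
\begin{equation}\label{fewLines}
\#\cL_1(H)\lessapprox M\phi r\delta^{-2}s^{-1}.
\end{equation}
If $s\le\delta/r$, this follows from $\#\cL\lesssim M\phi r^2\delta^{-3}$. Otherwise, the image under $\Phi$ of each line in $\cL_1(H)$ contains a segment of length $\gtrsim s$ that lies within $O(\delta/r)$ of $\Phi(Z_G)$. These segments lie in a common ball of radius $O(s)$. Rescale the ball and apply Theorem \ref{directions}. The directions of the image lines are covered by $\lessapprox\beta^{-2}$ balls of radius $\beta=\delta/(rs)$. Each ball corresponds to a box of original directions with dimensions $O(\beta\phi)\times O(\beta r)\times O(\beta r)$. Since $\beta r\gtrsim\delta$, such a box accounts for $O(M\beta^3\phi r^2\delta^{-3})$ lines. This proves \eqref{fewLines}.

Apply \eqref{multilinear} in each piece, and sum using \eqref{pieces}, \eqref{fewLines} and Cauchy--Schwarz:
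\[
\#F\,(\omega\mu^3)^{1/2}\lessapprox\sum_H\prod_{i=1}^3\#\cL_i(H)^{1/2}\lessapprox\big(M\phi r\delta^{-2}s^{-1}\big)^{1/2}D\#\cL .
\]
Together with \eqref{sLarge} and $\mu\#F=k\#\cL$, this gives $\omega\mu k^3\lessapprox M\phi r\delta^{-3}D^3$. Substituting $\mu=k\#\cL/\#F$ yields the first bound in \eqref{three}.
\end{proof}

\section{Sorting the lines into planks}\label{stopping}
In this section and the next two, $\cI$ is a configuration as in Proposition \ref{core}. Put $\phi_j=K^{-j}$, and let $\kappa_j$ be the dyadic cube of side $\phi_j$ that contains $v$. After a refinement, $\kappa_0$ is constant.

\begin{defn}
A \emph{clustering of level $j$ and width $r$} is a function $W$ on $\cI$ with the following properties.
\begin{itemize}
\item $W$ is a function of $\ell$, and it is also a function of $(x,\kappa_j)$.
\item $\kappa_j$ is a function of $W$.
\item For each value of $W$ there is an affine line $\Lambda_W\subset\RR^3$ with $\dist(v,\Lambda_W)\le r$.
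\end{itemize}
The values of $W$ are called \emph{classes}. We write $f_W$ for a unit vector parallel to $\Lambda_W$.
\end{defn}
Note that $(x,W)$ and $(x,\kappa_j)$ determine each other.

\begin{prop}\label{stop}
After a refinement, there is a clustering $W$ of level $J=O(1)$ and width $r$, where $K^3\delta<r\le\phi:=\phi_J$, such that each level $0\le j<J$ is of one of two types.
\begin{enumerate}
\item[(A)] $\kappa_{j+1}$ is a function of $(x,\kappa_j)$.
\item[(B)] There are a number $r_j>K^4\delta$ with $r\le r_j\le\phi_j$, and affine lines $\Lambda_j=\Lambda_j(x,\kappa_j)\subset\RR^3$ with $\dist(v,\Lambda_j)\le r_j/K^3$. If $f_j$ is a unit vector parallel to $\Lambda_j$, then for every label $g(\ell)\in S^2$ the event
\[
|f_j\wedge g|\le\psi_j:=r_j/(K\phi_j)
\]
is negligible.
\end{enumerate}
Moreover, one of the following alternatives holds.
\begin{itemize}
\item \emph{The thin case:} $r\le K^4\delta$.
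\item \emph{The broad case:} for all vectors $c(x,W)$ and affine lines $\Lambda(x,W)$ in $\RR^3$, the events $|v-c|\le\phi/K$ and $\dist(v,\Lambda)\le r/K^3$ are negligible.
\end{itemize}
\end{prop}
\begin{proof}
Begin with $j=0$, $r=1$ and $W$ constant. If at any time $r\le K^4\delta$, stop; this is the thin case. Otherwise make the first of the following moves that is available along some subsequence.
\begin{enumerate}
\item If some refinement has a clustering of level $j$ and width $r/K$, pass to this refinement and this clustering, and replace $r$ by $r/K$.
\item If $\kappa_{j+1}$ is a function of $(x,\kappa_j)$ on some refinement, pass to it and advance one level.
\item If on some refinement there are lines $\Lambda_j(x,\kappa_j)$ with $\dist(v,\Lambda_j)\le r/K^3$, pass to it, record $r_j=r$, and advance one level.
\end{enumerate}
To advance one level, replace $W$ by $(W,\kappa_{j+1})$, replace $r$ by $\min(r,\phi_{j+1})$, and increase $j$ by one. The result is a clustering: keep the old line $\Lambda_W$ if $r$ is unchanged, and otherwise use a line through the center of $\kappa_{j+1}$.

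Throughout the process $K^3\delta<r\le\phi_j$, and $r$ never increases. The process therefore ends after $O(1/\gamma)$ moves. If it ends because no move is available, then we are in the broad case. For the first of the two events, note that on it $\kappa_{J+1}$ takes $O(1)$ values for each $(x,\kappa_J)$.

It remains to verify the last assertion of (B) at a level where move 3 was made. Suppose $|f_j\wedge g(\ell)|\le\psi_j$ on a non-negligible event. Round $g$ to an element $\hat g$ of a $\psi_j$-net of $S^2$. Divide $\hat g^\perp$ into squares of side $r_j/K$. Let $\Lambda^*$ be the line parallel to $\hat g$ through the center of the square that contains the projection of $v$. Then $W^*=(\kappa_j,\Lambda^*)$ is a function of $\ell$, and $\dist(v,\Lambda^*)\le r_j/K$.

Fix $(x,\kappa_j)$. On our event there are $O(1)$ possibilities for $\hat g$. For each of them, the projections of the directions $v$ to $\hat g^\perp$ form a set of diameter $O(\psi_j\phi_j+r_j/K^3)=O(r_j/K)$. So $W^*$ takes $O(1)$ values, and on a refinement it is a clustering of width $r_j/K$. Move 1 was therefore available, a contradiction.
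\end{proof}

We next divide the classes into subclasses $U$. In the thin case, put $U=\ell$.

In the broad case, let $S_W$ be the linear map that scales $\RR f_W$ by $\phi$ and $f_W^\perp$ by $r$. Within a class, $S_W^{-1}v$ ranges over a set of diameter $O(1)$. Since $a=\xi-tv+O(\delta)$, the same is true of $S_W^{-1}a$ once $x$ is also fixed. Append to $W$ the unit lattice cube that contains $S_W^{-1}a$. After a refinement, the result is again a clustering for which Proposition \ref{stop} holds, and we continue to call it $W$.

Let $U$ consist of $W$ together with the dyadic cubes of side $K^{-5}$ that contain $S_W^{-1}a$ and $S_W^{-1}v$. Each class has $O(K^{30})$ subclasses, and any two lines in the same subclass satisfy
\begin{equation}\label{subclass}
a-a',\ v-v'\in S_W\big(B(0,O(K^{-5}))\big).
\end{equation}

In both cases, use Lemma \ref{uniform} to make $\ell$, $x$, $W$, $U$ and $(x,W)$ uniform. We may replace $k$ by $\#\cI/[\ell]$, since this is $\gtrapprox k$. Put
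\[
N=[W],\qquad\nu=[x,W]/[x].
\]
Thus there are $N$ classes, and $\approx\nu$ of them pass through each point. By (C2),
\begin{equation}\label{counts}
\#\{\ell:v\in B\}\lessapprox\delta^3[\ell]/\eta\ \text{ for each $\delta$-ball }B,\qquad\qquad N\gtrapprox\frac{\eta}{\phi r^2}.
\end{equation}

\section{A multiscale planebrush}\label{brush}
In this section we show that a subclass meets only a small fraction of the lines. As before, $(\ell_1,x)$ is a random incidence and $\ell_2$ is a random line through $x$.

\begin{prop}\label{planebrush}
There is a set $\cR$ of pairs $(U,\ell)$ with
\[
\#\cR\lessapprox\nu^{-2}\,[U]\,[\ell],
\]
such that $(U(\ell_1),\ell_2)\in\cR$ outside a negligible event.
\end{prop}

Complete the triple $(\ell_1,x,\ell_2)$ to a random \emph{path} as follows. Choose $(\ell_1',x_1)$ uniformly among the incidences with $U(\ell_1')=U(\ell_1)$. Independently, choose a random point $x_2$ on $\ell_2$. Each of the four incidences in the path is uniformly distributed on $\cI$.

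Write $x=(t,\xi)$ and $x_i=(t_i,\xi_i)$. For a level $j$ of type (B), let $\Lambda_j^1,f_j^1$ be the values of $\Lambda_j,f_j$ at $(\ell_1',x_1)$, and let $\Lambda_j^2,f_j^2$ be their values at $(\ell_2,x_2)$. We call the path \emph{good} if $|t-t_1|,|t-t_2|\ge\tau$ and the following hold at every level $j$ of type (B).
\begin{enumerate}
\item[(G1)] $|\det(v_2-v_1,f_j^1,f_j^2)|\ge\tau^8\psi_j$.
\item[(G2)] The vectors $a_1-a_1'$ and $v_1-v_1'$ have length $O(\phi/K^5)$ and lie within $O(r_j/K^4)$ of $\RR f_j^1$.
\end{enumerate}

\begin{lem}\label{mostGood}
The path is good outside a negligible event.
\end{lem}
\begin{proof}
The time $t_i$ is a random label of $\ell_i$, so the condition on the times follows from (C3).

Likewise, $f_j^i$ is a random label of $\ell_i$. It is $\psi_j$-spread by (B); for $i=1$, note that a label of $\ell_1$ is a random label of $\ell_1'$. Lemma \ref{determinant} now gives (G1).

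Condition (G2) is trivial in the thin case. In the broad case, outside a negligible event there is a line through $x_1$ in the class $W$ of $\ell_1'$ whose direction is at distance more than $\phi/K$ from $v_1'$. Both directions are within $r_j$ of each of the lines $\Lambda_W$ and $\Lambda_j^1$. Therefore $|f_W\wedge f_j^1|\lesssim Kr_j/\phi$. By \eqref{subclass}, the two vectors in (G2) have length $O(\phi/K^5)$, and their distance from $\RR f_j^1$ is
\[
\lesssim K^{-5}\big(\phi\cdot Kr_j/\phi+r\big)\lesssim r_j/K^4.\qedhere
\]
\end{proof}

\begin{lem}\label{unique}
Fix $x_1$ and $x_2$. The good paths with these endpoints give rise to $O(1)$ pairs $(W(\ell_1),W(\ell_2))$.
\end{lem}
\begin{proof}
The lines $\ell_1$ and $\ell_1'$ have the same class, and hence the same cubes $\kappa_j$ for $j\le J$. The class of $\ell_i$ is determined by $x_i$ and $\kappa_J(\ell_i)$. Since $J=O(1)$, it is enough to prove the following for each $j<J$: once $\kappa_j(\ell_1)$ and $\kappa_j(\ell_2)$ are fixed, there are $O(1)$ possibilities for $\kappa_{j+1}(\ell_1)$ and $\kappa_{j+1}(\ell_2)$. This is immediate at a level of type (A).

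Suppose $j$ has type (B). The lines $\Lambda_j^i$ and the vectors $f^i=f_j^i$ are now fixed. Put $\rho=r_j/K^3$, so that $K\delta\le\rho\le\phi_{j+1}$. For a good path, define $u_i=(\xi-\xi_i)/(t-t_i)$. Then
\[
u_2=v_2+O(K\delta),\qquad u_1=v_1'+\frac{(a_1-a_1')+t(v_1-v_1')+O(\delta)}{t-t_1}.
\]
Using (G2) and $|t-t_1|\ge1/K$, we obtain, for $i=1,2$,
\begin{equation}\label{ui}
u_i=v_i+O(\phi_{j+1}),\qquad\dist(u_i,\Lambda_j^i)\lesssim\rho,\qquad\dist(v_i,\Lambda_j^i)\lesssim\rho.
\end{equation}
In particular $u_i-v_i$ lies within $O(\rho)$ of $\RR f^i$. Since $\rho\le\psi_j/K^2$, condition (G1) gives
\begin{equation}\label{detu}
|\det(u_2-u_1,f^1,f^2)|\gtrsim\tau^8\psi_j .
\end{equation}

Take a second good path with the same endpoints and the same cubes $\kappa_j$, and mark its data with bars. By \eqref{ui}, $\bar u_i-u_i=s_if^i+O(\rho)$ for some real numbers $s_i$. Both paths satisfy the identity
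\[
\xi_1+(t-t_1)u_1=\xi_2+(t-t_2)u_2 .
\]
Subtracting one instance from the other, we get
\[
(\bar t-t)(u_1-u_2)+(\bar t-t_1)s_1f^1-(\bar t-t_2)s_2f^2=O(\rho).
\]
Solve this linear system using \eqref{detu}. Since $|\bar t-t_i|\ge\tau$ and $\tau^9=1/K$,
\[
|s_i|\lesssim\frac{\rho}{\tau^9\psi_j}=\phi_{j+1}.
\]
By \eqref{ui} again, $|\bar v_i-v_i|\lesssim\phi_{j+1}$. This leaves $O(1)$ possibilities for each cube $\kappa_{j+1}(\ell_i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planebrush}]
Let $\cR$ be the set of pairs $(U(\ell_1),\ell_2)$ that arise from a triple $(\ell_1,x,\ell_2)$ for which at least half of the completions are good. By Lemma \ref{mostGood}, a random triple has this property outside a negligible event.

To bound $\#\cR$, choose two \emph{independent} random incidences $(\ell_1',x_1)$ and $(\ell_2,x_2)$. Given $x_1$ and $x_2$, any particular pair of classes occurs with probability $\lessapprox\nu^{-2}$. By Lemma \ref{unique}, the two incidences are the ends of a good path with probability $\lessapprox\nu^{-2}$.

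On the other hand, conditioned on any value of $(U(\ell_1'),\ell_2)$ in $\cR$, they are the ends of a good path with probability at least $1/2$. So $(U(\ell_1'),\ell_2)\in\cR$ with probability $\lessapprox\nu^{-2}$. The bound on $\#\cR$ follows because $U$ and $\ell$ are uniform.
\end{proof}

\section{Proof of Proposition \ref{core}}\label{endgame}
\subsection{The thin case}
There are $\approx k^2[\ell]^2/[x]$ triples $(\ell_1,x,\ell_2)$. By Proposition \ref{planebrush} and Lemma \ref{twoLines}, most of them satisfy $(\ell_1,\ell_2)\in\cR$ and $|v_1-v_2|\ge\tau$. Such a pair of lines shares $O(1/\tau)$ points. Hence
\begin{equation}\label{thin1}
[x]\gtrapprox K^{-1}k^2\nu^2.
\end{equation}

We bound the same quantity in a second way by C\'ordoba's argument \cite{C}. By Cauchy--Schwarz, at least $k^2[\ell]^2/(\nu[x])$ triples have $W(\ell_1)=W(\ell_2)$. Fix $\ell_1$ and a dyadic number $\vartheta\gtrsim\delta$, and consider the lines $\ell_2$ in the same class with $|v_2-v_1|+\delta\sim\vartheta$. Since $r\le K^4\delta$, their directions are covered by $O(K^8\vartheta/\delta)$ balls of radius $\delta$. Each of these lines shares $O(1/\vartheta)$ points with $\ell_1$. By \eqref{counts}, the total number of triples with $W(\ell_1)=W(\ell_2)$ is therefore $\lessapprox K^8\delta^2[\ell]^2/\eta$. As $k\lesssim1/\delta$, this gives
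\begin{equation}\label{thin2}
\nu[x]\gtrapprox K^{-8}k^4\eta .
\end{equation}
Multiplying \eqref{thin1} by the square of \eqref{thin2} yields
\[
[x]\gtrapprox K^{-6}k^{10/3}\eta^{2/3},
\]
which is stronger than required.

\subsection{The broad case}
Choose a random incidence $(\ell_1,x)$, with class $W$. Independently choose two random lines $\ell_2,\ell_3$ of class $W$ through $x$, and a random line $\ell'$ through $x$ with no restriction on its class. We claim that outside a negligible event,
\begin{equation}\label{typical}
\begin{gathered}
(U(\ell_1),\ell')\in\cR,\qquad\Delta(\ell_1,\ell_2,\ell_3)\ge\omega:=\phi r/K^4,\\
\max_{i=2,3}\Delta(\ell_1,\ell_i,\ell')\ge\omega':=\phi/K^8.
\end{gathered}
\end{equation}
The first assertion is Proposition \ref{planebrush}.

For the others, put $p=v_2-v_1$, $q=v_3-v_1$ and $e=v'-v_1$. Outside a negligible event, the broad alternative of Proposition \ref{stop} shows that $|p|\ge\phi/K$ and that $v_3$ is at distance at least $r/K^3$ from the line through $v_1$ and $v_2$. This proves the second assertion.

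By Lemma \ref{twoLines}, we may also assume that $|e|\ge\tau$ and $|e\wedge f_W|\ge\tau^3$. If $r\le\phi/K^3$, then $p=sf_W+O(r)$ with $|s|\gtrsim\phi/K$, and so $|e\wedge p|\gtrsim\tau^3\phi/K$. If $r>\phi/K^3$, we use the inequality
\[
|e|\,|p\wedge q|\lesssim|q|\,|e\wedge p|+|p|\,|e\wedge q|
\]
together with $|p|,|q|\lesssim\phi$. It shows that $\max(|e\wedge p|,|e\wedge q|)\gtrsim\tau r/K^4$. In either case the third assertion follows.

For a class $W$, let $\cL'_W$ be the set of lines $\ell'$ such that $(U,\ell')\in\cR$ for some subclass $U$ of $W$. Then
\[
\sum_W\#\cL'_W\le\#\cR\lessapprox K^{30}N[\ell]/\nu^2 .
\]
By uniformity and Markov's inequality, we can fix a class $W$ with two properties. First, $\#\cL'_W\lessapprox K^{30}[\ell]/\nu^2$. Second, for at least half of the points $x$ on lines of this class, \eqref{typical} holds with conditional probability at least $1/2$ given $(x,W)$.

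Let $F$ be the set of these points, let $\cL$ be the family of lines in the class, and let $\cL'=\cL'_W$. Let $\cL(x)$ and $\cL'(x)$ be the lines of these families through $x$. By uniformity and \eqref{counts}, the hypotheses of Proposition \ref{plank} hold with
\[
\#F\approx\frac{\nu[x]}{N},\qquad\#\cL\approx\frac{[\ell]}{N},\qquad\mu=\frac{k[\ell]}{\nu[x]},\qquad\mu'=\frac{k[\ell]}{[x]},\qquad M\lessapprox\frac{\delta^3[\ell]}{\eta}.
\]
For hypothesis (b) we have used the symmetry between $\ell_2$ and $\ell_3$. The two averages in that proposition satisfy
\[
\frac{\mu\,\#F}{\#\cL}\approx k,\qquad k'=\frac{\mu'\#F}{\#\cL'}\gtrapprox K^{-30}\,\frac{k\nu^3}{N}.
\]
Thus \eqref{plankBound} gives, with $C$ absolute,
\[
\frac{\nu[x]}{N}\gtrapprox K^{-C}\Big(\frac{k^4\eta}{N}\Big)^{1/4}\big(\phi rk^3\big)^{5/12}\Big(\frac{\phi k^3\nu^3}{N}\Big)^{1/3}.
\]
The factors of $\nu$ cancel. Using the bound on $N$ in \eqref{counts}, and then $\phi\ge r$, we conclude that
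\begin{equation}\label{final}
\begin{split}
[x]&\gtrapprox K^{-C}k^{13/4}\eta^{1/4}N^{5/12}\phi^{3/4}r^{5/12}\\
&\gtrapprox K^{-C}k^{13/4}\eta^{2/3}\phi^{1/3}r^{-5/12}\\
&\ge K^{-C}k^{13/4}\eta^{2/3}r^{-1/12}.
\end{split}
\end{equation}
Since $r\le1$, this proves Proposition \ref{core}.\qed

\begin{rem}\label{limit}
The thin case gives the exponent $10/3$, and \eqref{final} gains a power of $r$. So the argument has no room to spare only when $r$ is close to $1$, that is, when the lines are already trilinear at unit scale. To pass $13/4$ by this route, one would have to improve the trilinear estimate of \cite{GZ} for non-degenerate families satisfying the two-ends condition. We have not done this.
\end{rem}

\section{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{discrete}]
Assume first that \eqref{twoEnds} holds. If the conclusion were false under this assumption, there would be a sequence $\delta\to0$ of examples with $\#E/\eta_0\le\delta^\eps k^{13/4}$. Since $k\le1/\delta$, Propositions \ref{reduction} and \ref{core} give
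\[
\#E/\eta_0\gtrapprox K^{-C}k^{13/4}
\]
along a subsequence. The choice $\gamma=\eps/(2C)$ produces a contradiction.

The general case follows from Wolff's two-ends reduction \cite{W}. For each $\ell$, choose a dyadic interval $I\subset[0,1)$ with $|I|\ge\delta$ that maximizes $|I|^{-\eps}\#Y_I(\ell)$. Here $Y_I(\ell)$ is the set of points of $Y(\ell)$ with time in $I$. Then $\#Y_I(\ell)\ge\delta^\eps k$. After losing a factor $O(\log^2(1/\delta))$ in $\#\cL$, we may assume that $|I|=\rho$ and $k_1\le\#Y_I(\ell)<2k_1$ for all $\ell$, where $k_1\gtrsim\delta^\eps k$. Keep $k_1$ of these points on each line.

Let $\cL_I$ be the set of lines for which the chosen interval is $I$. Select a subset of $\gtrsim\rho^3\#\cL_I$ lines whose directions are $\delta/\rho$-separated. Dilate $I\times\RR^3$ by $1/\rho$, which does not change directions. By the maximality of $I$, condition \eqref{twoEnds} now holds at scale $\delta/\rho$. Hence $E$ has
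\[
\gtrsim\delta^\eps k_1^{13/4}\delta^3\#\cL_I
\]
points with time in $I$. Summing over the disjoint intervals $I$ proves the theorem with a constant multiple of $\eps$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Split $\tubes$ into $O(1)$ families and rotate each of them. We may then assume that $\delta$ is a power of $2$ and that the axes of the tubes are lines with $\delta$-separated directions of size at most $1$. Each tube meets $O(1)$ of the slabs $\{j\le t<j+1\}$, $j\in\ZZ$. It therefore suffices to bound the integral of $(\sum\chi_T)^{13/9}$ over $\{0\le t<1\}$.

Let $m(x)$ be the number of axes that pass near the point $x$. If $C_0$ is large, the integral is $\lesssim\delta^4\sum_xm(x)^{13/9}$. By dyadic pigeonholing, this is $\lessapprox\delta^4\mu^{13/9}\#E$ for a set $E$ on which $m\sim\mu$.

Pigeonholing again, we find a set $\cL$ of axes, each passing near $\sim k$ points of $E$, such that $\mu\#E\lessapprox k\#\cL$. On each axis, $\gtrsim k$ of these points have distinct times. Theorem \ref{discrete} gives $\#E\gtrapprox k^{13/4}\delta^3\#\cL$, and so $\mu\lessapprox k^{-9/4}\delta^{-3}$. Finally,
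\[
\delta^4\mu^{13/9}\#E\lessapprox\delta^4\mu^{4/9}k\,\#\tubes\lessapprox\delta^{-1/3}\,\delta^3\#\tubes .
\]
Taking the power $9/13$ proves the stated inequality. Since $\delta^3\#\tubes\lesssim1$, this is \eqref{maximal} at $p=13/4$. The smaller values of $p$ follow by interpolation with the trivial bound $\Vert\sum\chi_T\Vert_\infty\lesssim\delta^{-3}$.
\end{proof}

\end{document}
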